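\documentclass[12pt,a4paper]{amsart}
\usepackage[text={16cm,24.3cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}

\title{How to Fill an Array of Bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Kahn's basis conjecture predicts that from any $n\times n$ array of
  bases of a rank-$n$ matroid one can pick one element per cell so that
  all rows and columns become bases.  We prove its asymptotic form: all
  columns and all but $O((n\log n)^{2/3})$ rows can be made bases.  The
  rows are chosen one at a time by minimizing a potential, which is
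  controlled through short cycles in an exchange graph.
\end{abstract}

\maketitle

\section{Introduction}

Write the same basis of an $n$-dimensional vector space into every cell
of an $n\times n$ array, and pick one vector from each cell so that all
rows and columns are bases.  The result is a Latin square.  Kahn
conjectured that such a choice remains possible when each cell holds a
basis of its own \cite{HR}, and the same is expected in every matroid of
rank $n$.  Two special cases are famous.  For uniform matroids the
statement is the \emph{Dinitz conjecture}, which was proved by Galvin
\cite{Gal}.  If the cells of each column all hold the same basis, it is
\emph{Rota's basis conjecture}: any $n$ bases can be rearranged into $n$
disjoint transversal bases.

Progress on these problems is usually measured by the number of rows
which can be turned into bases while the columns stay independent.  In
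Rota's case, Geelen and Webb \cite{GW} obtained order $\sqrt n$ rows,
Dong and Geelen \cite{DG} order $n/\log n$, and Buci\'c, Kwan,
Pokrovskiy, and Sudakov \cite{BKPS} reached $(1/2-o(1))n$.  Pokrovskiy
\cite{Pok} found $n-o(n)$ rows which are almost bases, and Montgomery
and Sauermann \cite{MS} found $n-o(n)$ rows which are bases.  For Kahn's
conjecture the best bound we know of is $(1/2-o(1))n$, again due to
Buci\'c, Kwan, Pokrovskiy, and Sudakov \cite{BKPS,BKPS2}.  The general
problem has an extra difficulty.  In Rota's case a column only has to
avoid repetitions, whereas here it imposes a second arbitrary matroid
constraint on each cell.

We close the gap between $n/2$ and $n$ up to a term of lower order.
Theorem~\ref{thm:kahn} says that all $n$ columns and
$n-O((n\log n)^{2/3})$ prescribed rows can be made bases simultaneously.
This settles the asymptotic form of Kahn's conjecture.  We do not prove
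the exact conjecture.  In fact, our argument allows each row and each
column to carry its own matroid, and in that generality the exact
statement is false.

Section~\ref{sec:arrays} contains the precise statements and the three
classical facts about matroids on which we rely.  Each completed row
costs every later cell one element of its basis, and we call what is
left the list of that cell.  In Section~\ref{sec:dense} we formulate a
density condition on the lists of a row, and we show that it can be
checked on a small family of test sets.  Section~\ref{sec:exchange}
studies the exchange graph of a transversal basis inside dense lists.
The main step is Proposition~\ref{prop:local}, by which a transversal
basis that admits no short improving exchange is almost as cheap as the
average of the lists.  In Section~\ref{sec:rounding} this is turned into
a rounding theorem whose output is a full basis, and in
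Section~\ref{sec:filling} we apply that theorem row by row.

\section{Arrays of Bases}\label{sec:arrays}

We refer to \cite{Oxl} for matroid terminology.  All matroids are
finite, $\log$ is the natural logarithm, and $[n]:=\{1,\dots,n\}$.  For
a function $g$ and a set $X$ we write $g(X):=\sum_{e\in X}g(e)$.

\begin{thm}\label{thm:kahn}
  There is an absolute constant $C$ with the following property.  Let
  $B_{ij}$, for $i,j\in[n]$, be bases of a matroid of rank $n$.  Then
  there are elements $b_{ij}\in B_{ij}$ such that
  $\{b_{1j},\dots,b_{nj}\}$ is a basis for every $j\in[n]$, and
  $\{b_{i1},\dots,b_{in}\}$ is a basis for every
  $i\le n-C(n\log n)^{2/3}$.
\end{thm}

It is convenient to separate the roles of rows and columns.  An
\emph{$m\times n$ matroid array} consists of pairwise disjoint
$n$-element sets $B_{ij}$, for $i\in[m]$ and $j\in[n]$, a matroid $M_i$
on $\bigcup_j B_{ij}$ for each $i$, and a matroid $N_j$ on
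$\bigcup_i B_{ij}$ for each $j$, such that $B_{ij}$ is a basis of both
$M_i$ and $N_j$.  A \emph{filling} is a choice of elements
$b_{ij}\in B_{ij}$ whose $i$-th row is a basis of $M_i$ and whose $j$-th
column is independent in $N_j$, for all $i$ and $j$.

\begin{thm}\label{thm:array}
  There is an absolute constant $C$ such that every $m\times n$ matroid
  array with $m\le n-C(n\log n)^{2/3}$ has a filling.  For all
  sufficiently large $n$ one can take $C=501$.
\end{thm}

The proof occupies Sections \ref{sec:dense} to \ref{sec:filling}.  We
first draw the consequences.

\begin{proof}[Proof of Theorem~\ref{thm:kahn}]
  Replace the sets $B_{ij}$ by disjoint copies, where copies of the same
  element are parallel.  Let $m$ be the number of indices $i\in[n]$ with
  $i\le n-C(n\log n)^{2/3}$.  The first $m$ rows, with the restrictions
  of the given matroid, form a matroid array, and
  Theorem~\ref{thm:array} fills it.  Each column is now an independent
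  set of size $m$.  An independent set of size less than $n$ can be
  enlarged by an element of any given basis, so the remaining $n-m$
  cells complete each column to a basis.
\end{proof}

If $B_{ij}$ depends on $j$ only, we recover the packing theorem of
Montgomery and Sauermann \cite{MS}, with an explicit error term.  One
can also keep all the rows and let the rank be slightly larger than the
array.

\begin{cor}
  Let $k\le n-C(n\log n)^{2/3}$.  From any $k\times k$ array of bases of
  a rank-$n$ matroid one can pick one element per cell so that each row
  and each column is an independent set of size $k$.
\end{cor}

\begin{proof}
  Extend the array arbitrarily to size $n\times n$ and apply
  Theorem~\ref{thm:kahn}.
\end{proof}

\begin{example}\label{ex:twist}
  Theorem~\ref{thm:array} fails for $m=n\ge2$.  Give the elements of
  each $B_{ij}$ the $n$ colors in $\Z/n\Z$, and call a set independent
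  in $M_i$ if its colors are distinct.  Define $N_j$ in the same way,
  except that $N_1$ reads every color $x$ in the cell $(1,1)$ as $x+1$.
  In a filling each row and each column would see every color once.
  Hence the colors read by the rows and those read by the columns would
  have the same sum, whereas these sums differ by $1$.  This kind of
  twist is familiar from correspondence coloring \cite{BK}, where the
  asymptotic edge coloring theorem is due to Molloy \cite{Mol}. \qed
\end{example}

Besides the max-flow min-cut theorem we use the following three results.

\begin{prop}[Rado; see {\cite[\S11.2]{Oxl}}]\label{prop:rado}
  Subsets $L_1,\dots,L_n$ of a matroid have an independent system of
  distinct representatives if and only if $\bigcup_{j\in J}L_j$ has rank
  at least $|J|$ for every $J\subseteq[n]$.
\end{prop}

\begin{prop}[Brualdi \cite{Bru}]\label{prop:brualdi}
  For any two bases $A$ and $B$ of a matroid there is a bijection
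  $\varphi:A\to B$ such that $B-\varphi(e)+e$ is a basis for every
  $e\in A$.
\end{prop}

\begin{prop}[Krogdahl; see {\cite[Theorem~39.13]{Sch}}]
  \label{prop:krogdahl}
  Let $Z$ be a basis of a matroid and $Z'$ a set of the same size.  Join
  $z\in Z\setminus Z'$ to $e\in Z'\setminus Z$ if $Z-z+e$ is a basis.
  If this bipartite graph has exactly one perfect matching, then $Z'$ is
  a basis.
\end{prop}

\section{Dense Lists}\label{sec:dense}

In this section and the next two we look at a single row.  Thus $n\ge3$,
and $M$ is a matroid of rank $n$ whose ground set $E$ is the disjoint
union of bases $B_1,\dots,B_n$.  The indices $j\in[n]$ are the
\emph{cells}.  A \emph{transversal basis} is a basis with one element in
each $B_j$.  For $L\subseteq E$ the \emph{list} of the cell $j$ is
$L_j:=L\cap B_j$.  For $J\subseteq[n]$ we put
$B_J:=\bigcup_{j\in J}B_j$ and $L_J:=L\cap B_J$.

A pair $(a,c)\in[n]^2$ is \emph{balanced} if $3a+c\ge n$ and
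$a+3c\ge n$.  This holds whenever $a+c\ge n$, and it implies
$\max\{a,c\}\ge n/4$.  Given $p>0$, we say that $L$ is \emph{$p$-dense}
if
\begin{equation}\label{eq:dense}
  |L_J\setminus F| \ \ge \ p\,|J|\,c
\end{equation}
for all $J\subseteq[n]$ and all $F\subseteq E$ of rank $n-c$ such that
$(|J|,c)$ is balanced.  Every basis has at least $c$ elements outside a
set of rank $n-c$, so $E$ itself is $1$-dense.

\begin{lem}\label{lem:exists}
  Every $p$-dense set contains a transversal basis.
\end{lem}

\begin{proof}
  Suppose that $L_J$ has rank $n-c<|J|$.  Then $(|J|,c)$ is balanced,
  and $F=L_J$ violates \eqref{eq:dense}.  Hence
  Proposition~\ref{prop:rado} applies.
\end{proof}

There are very many inequalities \eqref{eq:dense}, but few of them
involve only a small number of elements.  The next lemma makes this
precise.  It is the random contraction argument which Karger and Stein
\cite{KS} use to count small cuts in graphs; for matroids and submodular
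functions see Quanrud \cite{Qua}.

\begin{lem}\label{lem:count}
  Let $J\subseteq[n]$ have size $a\ge1$, and let $\beta\in[n]$.  At most
  $n^{4\beta}$ flats $F$ of the restriction $M|B_J$ satisfy
  $|B_J\setminus F|\le\beta a$.
\end{lem}

\begin{proof}
  Draw $n-\beta$ elements of $B_J$ in turn, each uniformly among those
  outside the closure of its predecessors.  After $i$ draws there are at
  least $a(n-i)$ candidates.  So a fixed flat $F$ as in the statement
  contains all the drawn elements with probability at least
  \[
  \prod_{i=0}^{n-\beta-1}\Bigl(1-\frac{\beta}{n-i}\Bigr)
  \ = \ \binom{n}{\beta}^{-1}.
  \]
  A flat which contains the drawn elements is spanned by them and at
  most $\beta$ further elements.  Thus each outcome lies in at most
  $(n^2+1)^\beta$ flats.  Taking expectations, the number of flats in
  question is at most $\binom n\beta(n^2+1)^\beta\le n^{4\beta}$.
\end{proof}

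\begin{prop}\label{prop:tests}
  There is a family $\cT$ of subsets of $E$ such that
  \begin{equation}\label{eq:sum}
    \sum_{T\in\cT} n^{-80|T|/n} \ \le \ \frac1n \, ,
  \end{equation}
  and such that, for every $p>0$, each set $L$ with $|L\cap T|\ge p|T|$
  for all $T\in\cT$ is $p$-dense.
\end{prop}

\begin{proof}
  Let $\cT$ consist of the sets $T=B_J\setminus F$, where $F$ is a flat
  of $M|B_J$ of rank $n-c$ and $(|J|,c)$ is balanced.  Such a set has at
  least $|J|c$ elements.  Given any $J$ and $F$ as in \eqref{eq:dense},
  let $F'$ be the closure of $F\cap B_J$ in $M|B_J$.  Its rank is $n-c'$
  with $c'\ge c$.  Hence $B_J\setminus F'$ is a member of $\cT$ which is
  disjoint from $F$ and has at least $|J|c$ elements.  This proves the
  second assertion.

  For the first we fix one presentation $(J,F)$ of each $T\in\cT$, write
  $a=|J|$, and attach to $T$ an integer $\beta\ge1$ with
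  $|T|\ge\beta n/8$.

  If $c\ge n/4$ we take $\beta=a$, so that $|T|\ge\beta n/4$.  Given
  $\beta$, there are at most $n^\beta$ choices for $J$.  The rank of $F$
  is $n-c\le3\beta$, which leaves at most
  $(n^2+1)^{3\beta}\le n^{7\beta}$ choices for $F$.

  Otherwise $a\ge n/4$, and we take $\beta=\lceil|T|/a\rceil$.  Then
  $c\le\beta\le n$.  Since $|T|\ge a$, we also have
  $|T|\ge\beta a/2\ge\beta n/8$.  The set $J$ omits $n-a\le3c\le3\beta$
  cells, so it can be chosen in at most $(n+1)^{3\beta}\le n^{4\beta}$
  ways.  Lemma~\ref{lem:count} allows at most $n^{4\beta}$ choices for
  $F$.

  Altogether each $\beta$ is attached to at most $2n^{8\beta}$ sets, and
  each of these contributes at most $n^{-10\beta}$ to \eqref{eq:sum}.
  The sum is therefore at most $2/(n^2-1)\le1/n$.
\end{proof}

\section{Exchange Graphs}\label{sec:exchange}

Throughout this section $L$ is $p$-dense, and
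$Z=\{z_1,\dots,z_n\}\subseteq L$ is a transversal basis with
$z_j\in L_j$.  The \emph{exchange graph} is a directed multigraph on the
set of cells.  It has an arc $(j,e,k)$ from $j$ to $k$, with
\emph{label} $e$, whenever $e\in L_j$ and $Z-z_k+e$ is a basis.  The only
arc with label $z_j$ is the loop $(j,z_j,j)$.

We also fix a function $g:L\to\R_{\ge0}$ and a number $\lambda\ge1$.  The
\emph{weight} of the arc $(j,e,k)$ is $g(e)$, and its \emph{cost} is
$\lambda g(e)-g(z_k)$.  Weights and costs are added along walks.  We
abbreviate
\[
G \ := \ \frac{g(L)}{pn} \qquad\text{and}\qquad
H \ := \ \lceil\log_2n\rceil+1 \, .
\]
Our goal is the following estimate.

\begin{prop}\label{prop:local}
  Let $s$ be a positive integer.  Suppose that
  $g(Z\setminus Z')\le\lambda\,g(Z'\setminus Z)$ for every transversal
  basis $Z'\subseteq L$ with $|Z'\setminus Z|\le s+4H$.  Then
  \[
  g(Z) \ \le \ \lambda\Bigl(1+\frac{40H}{s}\Bigr)G \, .
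  \]
\end{prop}

Four lemmas are needed.  The first one translates density into a
property of the exchange graph which is invariant under reversing all
arcs.

\begin{lem}\label{lem:labels}
  If $J,K\subseteq[n]$ and $(|J|,|K|)$ is balanced, then the arcs from
  $J$ to $K$ carry at least $p\,|J|\,|K|$ distinct labels.
\end{lem}

\begin{proof}
  Let $F$ be the closure of $\{z_k : k\notin K\}$, which has rank
  $n-|K|$.  An element $e$ lies outside $F$ if and only if $Z-z_k+e$ is
  a basis for some $k\in K$.  So the labels in question form the set
  $L_J\setminus F$.
\end{proof}

\begin{lem}\label{lem:flow}
  There is a non-negative function $f$ on the arcs which sums to $1$
  over the arcs leaving any cell, to $1$ over the arcs entering any
  cell, and to at most $1/(pn)$ over the arcs with any given label.
\end{lem}

\begin{proof}
  We build a network.  The source is joined to each cell $j$ with
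  capacity $1$, and $j$ is joined to each $e\in L_j$ with capacity
  $1/(pn)$.  For each arc $(j,e,k)$ the node $e$ is joined to a second
  copy $k'$ of $k$ with infinite capacity.  Each $k'$ is joined to the
  sink with capacity $1$.  A flow of value $n$ gives the function $f$.

  Consider a cut of finite capacity.  Let $J$ be the set of cells on the
  side of the source, and let $K$ be the set of those $k$ for which $k'$
  is on the side of the sink.  Put $a=|J|$ and $c=|K|$.  The edges at
  the source and at the sink contribute $2n-a-c$, which is at least $n$
  if $a+c\le n$.  Otherwise $(a,c)$ is balanced.  Every label of an arc
  from $J$ to $K$ lies on the side of the sink, so by
  Lemma~\ref{lem:labels} the capacity is at least
  \[
  2n-a-c+\frac{ac}{n} \ = \ n+\frac{(n-a)(n-c)}{n} \ \ge \ n \, .
  \qedhere
  \]
\end{proof}

Next we connect all cells through one hub, by a ball growing argument in
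the spirit of Leighton and Rao \cite{LR}.

\begin{lem}\label{lem:hub}
  There is a cell $h$, and for each cell $v$ there are a walk from $h$
  to $v$ and a walk from $v$ to $h$, such that each of these $2n$ walks
  has at most $2H$ arcs and their total weight is at most $40HG$.
\end{lem}

\begin{proof}
  Call an arc \emph{light} if its weight is at most $16G/n$.  Fewer than
  $pn^2/16$ elements $e\in L$ have $g(e)>16G/n$.  By
  Lemma~\ref{lem:labels} there is a light arc from $J$ to $K$ whenever
  $|J|,|K|\ge n/4$.  Let $\Gamma^i(U)$ be the set of endpoints of the
  walks which start in $U$ and consist of exactly $i$ light arcs.  We
  have just seen that $|U|\ge n/4$ implies $|\Gamma^1(U)|>3n/4$.

  If $|\Gamma^i(U)|>3n/4$ and $U$ is split into two parts, then one part
  $U'$ has $|\Gamma^i(U')|>3n/8$, and hence $|\Gamma^{i+1}(U')|>3n/4$.
  After at most $\lceil\log_2n\rceil$ halvings we find that every set of
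  at least $n/4$ cells contains a cell which reaches more than $3n/4$
  cells by walks of at most $H$ light arcs.  So fewer than $n/4$ cells
  lack this property.  The same holds with all arcs reversed, and we
  choose a cell $h$ which has the property in both directions.

  More than $3n/4$ cells now have a walk from $h$ with at most $H$ arcs
  and weight at most $16HG/n$.  We reach the others in rounds.  Let $R$
  be the set of cells still without a walk, and assume that
  $0<\rho:=|R|<n/4$.  Let $K$ be the set of cells in $R$ which are not
  entered by any arc from $J:=[n]\setminus R$ of weight at most
  $4G/\rho$.  Fewer than $pn\rho/4$ elements $e\in L$ have
  $g(e)>4G/\rho$.  If $|K|\ge\rho/2$, then $(|J|,|K|)$ is balanced, and
  the arcs from $J$ to $K$ carry at least $3pn\rho/8$ labels.  This
  contradicts the definition of $K$, so $|K|<\rho/2$.  We give each cell
  of $R\setminus K$ a walk by appending one arc of weight at most
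  $4G/\rho$ to an existing walk, and we replace $R$ by $K$.

  There are at most $H$ rounds.  The final walk to a cell $v$ contains
  at most one arc from each round, and only from rounds at whose start
  $v$ belonged to $R$.  Thus each round contributes at most
  $\rho\cdot4G/\rho=4G$ to the total weight, and the $n$ walks from $h$
  weigh at most $16HG+4HG$.  The walks to $h$ are obtained by reversing
  all arcs.
\end{proof}

The last lemma is a standard step in weighted matroid intersection; see
\cite[\S41.3]{Sch}.  We include a proof in order to keep track of the
length.

\begin{lem}\label{lem:cycle}
  If some closed walk with at most $S$ arcs has negative cost, then
  there is a transversal basis $Z'\subseteq L$ with
  $|Z'\setminus Z|\le S$ and
  $\lambda\,g(Z'\setminus Z)<g(Z\setminus Z')$.
\end{lem}

\begin{proof}
  Let $Q$ be a closed walk of negative cost with the fewest arcs.  It is
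  a cycle without repeated cells.  Let $V$ be its set of cells, and let
  $(j,e_j,\sigma(j))$, for $j\in V$, be its arcs.  No $e_j$ lies in $Z$,
  because the loop labeled $z_j$ has non-negative cost.  Let $Z'$ arise
  from $Z$ by replacing $z_j$ with $e_j$ for all $j\in V$.  The cost of
  $Q$ equals $\lambda g(Z'\setminus Z)-g(Z\setminus Z')$, so it remains
  to show that $Z'$ is a basis.

  If it is not, then Proposition~\ref{prop:krogdahl} gives a permutation
  $\tau\ne\sigma$ of $V$ such that all the triples $(j,e_j,\tau(j))$ are
  arcs.  For each $j$ with $\tau(j)\ne\sigma(j)$, let $Q_j$ be the cycle
  formed by this arc and the path in $Q$ from $\tau(j)$ to $j$; the path
  is empty if $\tau(j)=j$.  The cells of $Q_j$ form a proper cyclic
  interval of $Q$, and its cost is the sum of $\lambda g(e_v)-g(z_v)$
  over these cells $v$.  If $\tau(v)\ne\sigma(v)$, then exactly one of
  the intervals ends at $v$ and exactly one starts at $\sigma(v)$.
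  Otherwise none ends at $v$ and none starts at $\sigma(v)$.  Hence all
  cells of $V$ lie in the same number $\nu\ge1$ of intervals.  The costs
  of the cycles $Q_j$ add up to $\nu$ times the cost of $Q$.  So one of
  them is negative, against the choice of $Q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
  By Lemma~\ref{lem:cycle}, every closed walk with at most $s+4H$ arcs
  has non-negative cost.  Start at a uniformly random cell $v_0$ and
  take $s$ random steps, using the function $f$ of Lemma~\ref{lem:flow}
  as transition probabilities.  Each of the cells $v_0,\dots,v_s$
  visited is uniformly distributed.  Hence each step has expected cost
  at most $(\lambda G-g(Z))/n$.  Close up the walk by going from $v_s$
  to $h$ and from $h$ to $v_0$ as in Lemma~\ref{lem:hub}.  This adds at
  most $4H$ arcs, of expected weight at most $40HG/n$.  The cost of an
  arc is at most $\lambda$ times its weight, and we conclude that
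  \[
  0 \ \le \ \frac sn\bigl(\lambda G-g(Z)\bigr)+\frac{40\lambda HG}{n} \, .
  \]
  This is the claimed inequality.
\end{proof}

\section{Rounding}\label{sec:rounding}

Suppose that all lists have about $pn$ elements and that each cell picks
one of them at random.  The resulting set meets a given $A\subseteq L$
in about $|A|/(pn)$ elements, but it is unlikely to be a basis.  The next
result shows that a transversal basis can do nearly as well, as measured
by exponential moments.

\begin{thm}\label{thm:round}
  Let $L$ be $p$-dense, let $0<\theta\le10^{-4}/H$, and put
  \[
  u \ := \ \frac{1+50\sqrt{\theta H}}{pn} \, .
  \]
  For any subsets $A_1,\dots,A_q$ of $L$ and any $w_1,\dots,w_q\ge0$
  there is a transversal basis $Z\subseteq L$ with
  \begin{equation}\label{eq:round}
    \sum_{\ell=1}^q w_\ell\,
    \exp\bigl(\theta\,(|A_\ell\cap Z|-u|A_\ell|)\bigr)
    \ \le \ \sum_{\ell=1}^q w_\ell \, .
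  \end{equation}
\end{thm}

\begin{proof}
  By Lemma~\ref{lem:exists} we may choose a transversal basis
  $Z\subseteq L$ which minimizes the left hand side of \eqref{eq:round}.
  Put
  \[
  y_\ell \ := \ \theta\,(|A_\ell\cap Z|-u|A_\ell|)
  \qquad\text{and}\qquad
  g(e) \ := \sum_{\ell\,:\,e\in A_\ell}w_\ell\exp(y_\ell) \, .
  \]
  Let $\gamma:=\sqrt{\theta H}\le1/100$ and $s:=\lceil H/\gamma\rceil$.
  Then $\theta(s+4H)\le\gamma+5\gamma^2\le2\gamma$.

  Let $Z'\subseteq L$ be a transversal basis with
  $|Z'\setminus Z|\le s+4H$.  Passing from $Z$ to $Z'$ changes $y_\ell$
  by $d_\ell=\theta(a_\ell-r_\ell)$, where
  $a_\ell=|A_\ell\cap(Z'\setminus Z)|$ and
  $r_\ell=|A_\ell\cap(Z\setminus Z')|$.  As $|d_\ell|\le2\gamma$, we have
  \[
  \exp(d_\ell)-1 \ \le \ d_\ell+d_\ell^2 \ \le \
  \theta\bigl((1+2\gamma)a_\ell-(1-2\gamma)r_\ell\bigr) \, .
  \]
  Multiply by $w_\ell\exp(y_\ell)$ and sum over $\ell$.  The minimality
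  of $Z$ gives
  \[
  (1-2\gamma)\,g(Z\setminus Z') \ \le \ (1+2\gamma)\,g(Z'\setminus Z) \, .
  \]
  So Proposition~\ref{prop:local} applies with $\lambda=1+5\gamma$, and
  \[
  g(Z) \ \le \ (1+5\gamma)(1+40\gamma)\,\frac{g(L)}{pn} \ \le \ u\,g(L) \, .
  \]
  Finally, $\exp(y)-1\le y\exp(y)$ for all real $y$.  Therefore
  \[
  \sum_\ell w_\ell\bigl(\exp(y_\ell)-1\bigr) \ \le \
  \sum_\ell w_\ell\,y_\ell\exp(y_\ell) \ = \
  \theta\bigl(g(Z)-u\,g(L)\bigr) \ \le \ 0 \, . \qedhere
  \]
\end{proof}

\begin{remark}
  The idea of cutting long exchanges into short pieces appears in the
  local search algorithm of Lee, Sviridenko, and Vondr\'ak \cite{LSV},
  and in the dependent rounding of Chekuri, Vondr\'ak, and Zenklusen
  \cite{CVZ}.  Their methods apply to any two matroids, and they produce
  common independent sets which may fall short of a basis.  Density lets
  us close each piece through the hub, so that no cell is left empty.
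\end{remark}

\section{Filling the Array}\label{sec:filling}

We return to an $m\times n$ matroid array and choose its rows from top
to bottom.  Theorem~\ref{thm:round} is used to select each row in such a
way that the lists of all later rows remain dense.

\begin{proof}[Proof of Theorem~\ref{thm:array}]
  The case $n=1$ is trivial, and any finite set of other values of $n$
  is covered by enlarging $C$.  We put
  \[
  \varepsilon:=\Bigl(\frac{\log^2n}{n}\Bigr)^{1/3}, \qquad
  \alpha:=\frac{\varepsilon^2}{H} \, , \qquad
  \eta:=\frac{80\log n}{\alpha n} \, ,
  \]
  and we assume that $n$ is so large that $\varepsilon\le10^{-6}$,
  $\varepsilon n\ge20$, and $H\le2\log n$.  Then
  $\eta\le160\varepsilon$.  Since $\varepsilon n=(n\log n)^{2/3}$, we
  have to treat $m\le(1-501\varepsilon)n$.

  The density of the lists will be tracked by the sequence
  \[
  p_0:=1 \, , \qquad
  p_{t+1}:=p_t-\frac1n\Bigl(1+\frac{250\varepsilon}{\sqrt{p_t}}\Bigr) .
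  \]
  We claim that $p_t\ge\varepsilon$ for all $t\le m$.  As long as
  $p_t\ge\varepsilon$, we have $p_t-p_{t+1}\le2/n$, and hence
  $p_{t+1}\ge0.9\,p_t$.  Moreover,
  $\sqrt{p_t}-\sqrt{p_{t+1}}\ge(p_t-p_{t+1})/(2\sqrt{p_t})$.  So the
  function $\psi(x):=x-500\varepsilon\sqrt x$ satisfies
  \[
  \psi(p_t)-\psi(p_{t+1}) \ \le \
  (p_t-p_{t+1})\Bigl(1-\frac{250\varepsilon}{\sqrt{p_t}}\Bigr)
  \ \le \ \frac1n \, .
  \]
  By induction, $p_t\ge\psi(p_t)\ge1-500\varepsilon-t/n\ge\varepsilon$
  for $t\le m$, as claimed.

  Let $\cT_i$ be the family which Proposition~\ref{prop:tests} provides
  for the matroid $M_i$.  For $t=0,1,\dots,m$ we construct a filling of
  the first $t$ rows, with columns $I_1^t,\dots,I_n^t$, together with
  lists $L_{ij}^t\subseteq B_{ij}$ for $i>t$.  Writing
  $L_i^t:=\bigcup_jL_{ij}^t$, we require that each $L_{ij}^t$ is a basis
  of the contraction $N_j/I_j^t$,  and that
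  \begin{equation}\label{eq:potential}
    \Phi_t \ := \ \sum_{i>t}\ \sum_{T\in\cT_i}
    \exp\Bigl(\alpha(1-\eta)|T|-\frac{\alpha}{p_t}\,|T\cap L_i^t|\Bigr)
    \ \le \ 1 \, .
  \end{equation}
  The quantity $\Phi_t$ plays the role of a pessimistic estimator in the
  sense of Raghavan \cite{Rag}.  We start with $L_{ij}^0=B_{ij}$.  The
  summand for $T$ in $\Phi_0$ equals $n^{-80|T|/n}$, so
  $\Phi_0\le m/n\le1$ by \eqref{eq:sum}.

  Suppose that the construction is done for some $t<m$.  No summand in
  \eqref{eq:potential} exceeds $1$.  Hence
  $|T\cap L_{t+1}^t|\ge(1-\eta)p_t|T|$ for all $T\in\cT_{t+1}$.  This
  means that $L:=L_{t+1}^t$ is $p$-dense in $M_{t+1}$ for
  $p:=(1-\eta)p_t$.

  For each $i>t+1$ and each $j$ we apply Proposition~\ref{prop:brualdi}
  to the bases $L_{t+1,j}^t$ and $L_{ij}^t$ of $N_j/I_j^t$.  For fixed
  $i$, the resulting maps combine into one bijection
  $\varphi_i:L\to L_i^t$.  Let $Z=\{z_1,\dots,z_n\}\subseteq L$ be any
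  transversal basis of $M_{t+1}$.  If we use $Z$ as row $t+1$, then the
  column $I_j^{t+1}:=I_j^t+z_j$ is independent, and
  \[
  L_{ij}^{t+1} \ := \ L_{ij}^t-\varphi_i(z_j)
  \]
  is a basis of $N_j/I_j^{t+1}$.  So it only remains to find $Z$ with
  $\Phi_{t+1}\le\Phi_t$.

  Let $\theta:=\alpha/p_{t+1}$.  Then
  $\theta H=\varepsilon^2/p_{t+1}\le\varepsilon\le10^{-4}$, and the
  number $u$ of Theorem~\ref{thm:round} satisfies
  \[
  np_tu \ = \ 1+\frac{\eta+50\varepsilon/\sqrt{p_{t+1}}}{1-\eta}
  \ \le \ 1+\frac{(160+53)\,\varepsilon}{(1-\eta)\sqrt{p_t}}
  \ \le \ 1+\frac{250\varepsilon}{\sqrt{p_t}} \, .
  \]
  Thus $p_t(1-u)\ge p_{t+1}$ or, equivalently,
  \begin{equation}\label{eq:drift}
    \theta(1-u) \ \ge \ \frac{\alpha}{p_t} \, .
  \end{equation}
  For $i>t+1$ and $T\in\cT_i$ we define
  \[
  A_T:=\varphi_i^{-1}(T\cap L_i^t) \qquad\text{and}\qquad
  w_T:=\exp\bigl(\alpha(1-\eta)|T|-\theta(1-u)|A_T|\bigr) \, .
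  \]
  Then $|T\cap L_i^t|=|A_T|$ and $|T\cap L_i^{t+1}|=|A_T|-|A_T\cap Z|$.
  Consequently,
  \[
  \Phi_{t+1} \ = \ \sum_{i>t+1}\ \sum_{T\in\cT_i}
  w_T\exp\bigl(\theta\,(|A_T\cap Z|-u|A_T|)\bigr) \, .
  \]
  Theorem~\ref{thm:round} supplies a transversal basis $Z$ for which
  this is at most the sum of all $w_T$.  By \eqref{eq:drift}, each $w_T$
  is at most the summand for $T$ in $\Phi_t$.  Hence
  $\Phi_{t+1}\le\Phi_t\le1$, and at $t=m$ we arrive at a filling.
\end{proof}

The exponent $2/3$ comes from balancing two losses.  The number of test
sets costs the fraction $\eta$ of the rows, and this favors a large
value of $\alpha$.  Rounding costs a fraction of order
$\sqrt{\alpha H}$, and this favors a small one.  We end with two
questions.

\begin{itemize}
\item Does every $(n-1)\times n$ matroid array have a filling?  By
  Example~\ref{ex:twist} this would be best possible.
\item Can the filling in Theorem~\ref{thm:array} be found in polynomial
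  time, given independence oracles?  The potential \eqref{eq:potential}
  has exponentially many terms.
\end{itemize}

\end{document}
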